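\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\p}{\partial}
\newcommand{\IC}{\mathbb C}
\newcommand{\IR}{\mathbb R}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}

\begin{document}
\title{Resolution of singularities of tensor fields on threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 14E15, 32S45; Secondary 32S65, 58A17, 14E30}
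\keywords{Resolution of singularities, tensor fields, Pfaff equations, weighted blowing-up, log canonical singularities}

\begin{abstract}
We ask whether an arbitrary rational tensor field on a complex algebraic variety acquires only log canonical singularities after finitely many weighted blowings-up, and we prove that it does in dimension three. No symmetry or integrability is assumed. The statement was known for vector fields (Panazzolo, McQuillan--Panazzolo) and for integrable $1$-forms (Cano). It now covers, for example, non-integrable Pfaff equations, symmetric differentials and fields of endomorphisms. The main ingredient is a semicontinuity theorem for polynomial tensors in two variables, proved by intersection theory on a surface of Picard number two.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

How far can blowing up simplify a differential form? Belotto da Silva, Bierstone, Grandjean and Milman \cite{BBGM}, extending work of Hsiang and Pati \cite{HP}, showed that a threefold has a resolution on which the pull-backs of its K\"ahler differentials are generated by differentials of monomials. That sheaf is generated by exact forms. Here we consider arbitrary forms, and in fact arbitrary tensors.

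Let $X_0$ be an irreducible complex algebraic variety of dimension $n$. A \emph{tensor field of degree $p$} on $X_0$ is a nonzero rational section $\theta$ of $T_{X_0}^{\otimes p}$, taken up to multiplication by a rational function. Covariant tensors are included: contraction with a rational $n$-vector replaces a covariant index by $n-1$ contravariant ones, and a $q$-form by a tensor field of degree $n-q$.

Let $X$ be a smooth model with a simple normal crossings divisor $E$. Locally, we can rescale $\theta$ to a section of $T_X(-\log E)^{\otimes p}$ that vanishes along no divisor. We call this section a \emph{generator} and again denote it $\theta$. For a prime divisor $F$ over $X$, let $\ord_F\theta$ be the order of the generator along $F$ as a section of $T(-\log F)^{\otimes p}$. The tensor field is \emph{log canonical} on $(X,E)$ if
\[
\ord_F\theta\le 0\quad\text{for every prime divisor $F$ over $X$.}
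\]
In other words, no further modification makes a generator vanish along a divisor. The condition is \'etale local, so it makes sense on an \emph{orbifold}, i.e., a smooth Deligne--Mumford stack with generically trivial stabilizers.

\begin{conjecture}[\emph{Resolution of singularities of tensor fields}]\label{conj:main}
For every tensor field $\theta$ on $X_0$, there are an orbifold $X$, a proper birational morphism $\pi:X\to X_0$ and a simple normal crossings divisor $E$ on $X$, such that $\theta$ is log canonical on $(X,E)$.
\end{conjecture}

We prove the conjecture for threefolds.

\begin{theorem}\label{thm:main}
Conjecture \ref{conj:main} holds if $\dim X_0=3$. Moreover, $\pi$ can be taken to be a resolution of singularities of $X_0$ followed by finitely many weighted blowings-up whose centres are smooth and have normal crossings with the boundary. The divisor $E$ can be required to contain the inverse image of any given proper closed subset of $X_0$.
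\end{theorem}

On the resulting model, at every point some coefficient of $\theta$ in a logarithmic frame vanishes to order at most $p$; to see this, take for $F$ the exceptional divisor of the blowing-up of the point. For a Pfaff equation $\omega=0$, integrable or not, the theorem provides a logarithmic generator $\omega$ of multiplicity at most two, whose order along every divisor $F$ is at most the log discrepancy of $(X,E)$ at $F$.

For vector fields, log canonical means that the linear part is not nilpotent at any zero \cite{MP}. In this case the result is due to Seidenberg \cite{Sei} in dimension two, and to Panazzolo \cite{Pan} and McQuillan and Panazzolo \cite{MP} in dimension three, where orbifolds cannot be avoided. For integrable $1$-forms on threefolds, Cano \cite{Cano} obtained more precise final forms using ordinary blowings-up. See \cite{CS} for a recent account of reduction of singularities of foliations. Related problems are resolution of Poisson subvarieties of threefolds \cite{LMPZ}, principalization in the presence of a foliation \cite{ABTW}, and the Hsiang--Pati problem in higher dimension \cite{BBGM,J}.

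We do not prove Conjecture \ref{conj:main} for $n\ge4$. Example \ref{ex:four} shows what stops our method there.

Several ideas in the proof are borrowed. Choosing a weighted centre by a lexicographic optimization comes from Abramovich, Temkin and W{\l}odarczyk \cite{ATW2} and McQuillan \cite{McQ}, and reading the invariant on a stratum of $E$ comes from \cite{ATW1}. Newton polygons with negative exponents are used as in \cite{Pan}, and the view of non-elementary singularities as unstable points is also Panazzolo's. The polygon in \S\ref{subsec:curves} is Hironaka's \cite{Hi}.

\subsection{Outline of the paper}
Weighted order of vanishing is semicontinuous for ideals, because a hypersurface of maximal contact can be found by differentiating a generator. For a tensor, derivatives contribute negative exponents and this argument is not available. We replace it by Proposition \ref{prop:plane}. Given a monomial valuation at a point of the affine plane, that proposition finds a single homogeneous valuation that is at least as large on the top-degree part of every polynomial tensor.

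In Section \ref{sec:inv}, we call a point of $E$ \emph{unstable} if the restriction of $\theta$ to its stratum has positive order for some choice of coordinates and weights, and \emph{elementary} otherwise. The best choice defines an invariant. The proof of Theorem \ref{thm:main} then has three steps (Section \ref{sec:outline}).

\smallskip\noindent
Step 1. Preparation, so that $\theta$ vanishes only on $E$ and vanishes identically on no stratum.

\smallskip\noindent
Step 2. Elimination of the unstable points, by weighted blowings-up of points and curves that improve the invariant (Section \ref{sec:improve}).

\smallskip\noindent
Step 3. Proof that $\theta$ is log canonical when all points are elementary (Section \ref{sec:lc}).

\subsection{Examples}

\begin{example}
One cannot ask for a nowhere vanishing generator, which would be the literal analogue of Hsiang--Pati coordinates. Euler's vector field $x^2\p_x+(y-x)\p_y$ has a divergent formal invariant curve. At the point through which this curve passes, the generator vanishes on every model.
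\end{example}

\begin{example}\label{ex:four}
Let $n=4$, $E=(u=0)$, $q=x^2+y^2+z^2$ and
\[
\theta=q^3(\p_x\wedge\p_y\wedge\p_z)^{\otimes2}+u\,(u\p_u)^{\otimes6}.
\]
The divisor $F$ obtained by blowing up the smooth part of the cone $u=q=0$ has $\ord_F\theta=1$. On the other hand, let $\lambda$ be a monomial valuation in any coordinates of $E$ at $0$, with weights $w_1,w_2,w_3$. Since $q$ is nondegenerate, $3\lambda(q)\le2(w_1+w_2+w_3)$. So the origin is elementary, although it is a limit of unstable points. Steps 2 and 3 rest on the fact that this does not happen in dimension three.
\end{example}

\section{Logarithmic order of a tensor}\label{sec:order}

We regard a tensor of degree $p$ as a $p$-linear function of $1$-forms. For a real valuation $\nu$, trivial on $\IC$, set
\[
\nu(\theta):=\inf_{f_1,\dots,f_p\neq0}\nu\Big(\theta\Big(\frac{df_1}{f_1},\dots,\frac{df_p}{f_p}\Big)\Big).
\]
The forms $df/f$ generate $\Omega^1(\log F)$ at the generic point of a divisor $F$. Hence for $\nu=\ord_F$ this agrees with the definition above, and it does not change when $\nu$ is extended to a finite field extension. We write $\ord_f$ when $F=(f=0)$. For a finite family $\Theta$ of tensors, possibly of different degrees, $\nu(\Theta)$ denotes the minimum over the family.

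In regular or formal coordinates $x_1,\dots,x_n$, a tensor without poles has an expansion
\[
\theta=\sum_{\gamma\in\IZ^n}x^\gamma c_\gamma ,
\]
where each $c_\gamma$ has constant coefficients in the frame $x_1\p_1,\dots,x_n\p_n$. The $\gamma$ with $c_\gamma\neq0$ are the \emph{exponents} of $\theta$. They satisfy $\gamma_i\ge-p$ and $\sum\gamma_i\ge-p$. A monomial change of variables acts linearly on exponents and does not alter the $c_\gamma$. A \emph{monomial valuation} is given by coordinates and weights $w_i\ge0$.

\begin{lemma}\label{lem:order}
\begin{enumerate}
\item If $\lambda$ is monomial with weights $w$, then $\lambda(\theta)$ is the minimum of $\langle w,\gamma\rangle$ over the exponents $\gamma$ of $\theta$.
\item If $\theta$ is a section of $T_X(-\log E)^{\otimes p}$ near the centre of $\nu$, and $\cI$ is the ideal of its coefficients, then $\nu(\theta)\le\nu(\cI)$.
\end{enumerate}
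\end{lemma}

\begin{proof}
The coefficients of $df/f$ in the basis $dx_i/x_i$ have $\lambda\ge0$, which gives (1). For (2), note that $\Omega^1_X(\log E)$ has a local basis of forms $df/f$.
\end{proof}

On a smooth surface, the sheaf $T(-\log f)$ of vector fields tangent to a reduced curve $f=f_1\cdots f_r=0$ is reflexive, hence locally free \cite{Sai}. So for a tensor $\theta$ without poles,
\begin{equation}\label{eq:factor}
\theta=f_1^{m_1}\cdots f_r^{m_r}\,\theta',\qquad m_i=\ord_{f_i}\theta,\quad \theta'\in T(-\log f)^{\otimes p}.
\end{equation}
Sections of $T(-\log f)$ vanish, as vector fields, at the singular points of the curve.

\section{Polynomial tensors in two variables}\label{sec:plane}

Fix rational weights $w_1\ge w_2>0$ for $x,y$. They grade polynomials and polynomial tensors, with $\deg\p_x=-w_1$ and $\deg\p_y=-w_2$. We write $\deg\theta$ for the weighted degree, $\theta^\tp$ for the homogeneous part of highest degree, and $\lambda$ for the monomial valuation with these weights.

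A \emph{homogeneous valuation} is a valuation that is monomial in a coordinate system formed by two homogeneous polynomials. In any such coordinates $\lambda$ is monomial too. So we can form nonnegative linear combinations of $\lambda$ and a homogeneous valuation, by adding weights.

\begin{lemma}\label{lem:degree}
Let $g=g_1\cdots g_r$ be a reduced homogeneous polynomial, with irreducible factors $g_i$, which is singular at $0$. Then $\deg g\ge w_1+w_2$, and every nonzero homogeneous polynomial tensor satisfies
\[
\deg\theta\ge\sum_i\ord_{g_i}(\theta)\deg g_i .
\]
\end{lemma}

\begin{proof}
Since $g$ is not a power of $y$, it contains a monomial of order at least two that is divisible by $x$. This gives the first assertion. By Saito's criterion \cite{Sai}, $T(-\log g)$ has the basis $w_1x\p_x+w_2y\p_y$, $g_y\p_x-g_x\p_y$. Both fields have degree $\ge0$. Apply \eqref{eq:factor}.
\end{proof}

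\begin{proposition}\label{prop:plane}
Let $\nu$ be either a positive multiple of $\ord_f$, with $f\in\IC[x,y]$ irreducible, or a valuation that is monomial, with positive rational weights, in some coordinates at a point of $\IC^2$. Then there is a homogeneous valuation $\mu$ such that
\[
\mu(\theta^\tp)\ge\nu(\theta)
\]
for every nonzero polynomial tensor $\theta$, of every degree $p\ge0$.
\end{proposition}

\begin{proof}
Suppose first that $\nu=\ord_f$. Write $\theta=f^m\theta'$ as in \eqref{eq:factor}. Then $\theta'$ takes polynomial values when each argument is $dx$, $dy$ or $df/f$. Taking parts of highest degree, we see that the same holds for $(\theta')^\tp$, with $f^\tp$ in place of $f$. Hence $\ord_g(\theta')^\tp\ge0$ for each irreducible factor $g$ of $f^\tp$. If the reduced curve $f^\tp=0$ is smooth at $0$, then $f^\tp=z^e$ for a homogeneous coordinate $z$, and we take $\mu_f:=e^{-1}\ord_z$. Otherwise $\deg\theta'\ge0$ by Lemma \ref{lem:degree}, and we take $\mu_f:=\lambda/\deg f$.

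Now let $\nu$ be monomial at a point $b$. After rescaling, both pairs of weights consist of coprime integers. Let $S$ be the weighted blowing-up of $\mathbb P(w_1,w_2,1)$ defined by $\nu$, as a normal surface. Let $F$ be its exceptional curve and $H$ the curve at infinity, so that
\[
\ord_F\theta=\nu(\theta),\qquad \ord_H\theta=-\deg\theta .
\]
The surface $S$ is projective, with quotient singularities and Picard number two, and $H^2>0$, $F^2<0$, $H\cdot F=0$. One extremal ray of the closed cone of curves is spanned by $F$. Let $R$ be the other.

\medskip\noindent
\emph{Case I. $R$ is spanned by an irreducible curve $C$ with $C^2<0$.} Then $C$ is the closure of an affine curve $f=0$, and $C\sim(\deg f)H-\nu(f)F$. So $C\cdot H>0$ and $C\cdot F>0$. Put $\Delta=H+F+C$ and
\[
D=\nu(\theta)F+\ord_f(\theta)\,C-(\deg\theta)H .
\]
We claim that $D\cdot C\le0$.

Let $\varphi:(S',\Delta')\to(S,\Delta)$ be a dlt modification \cite{Kol}. This means that $\Delta'$ is the sum of the strict transform of $\Delta$ and all exceptional curves, that $(S',\Delta')$ is dlt, and that $K_{S'}+\Delta'$ is $\varphi$-nef. Near each point of $\Delta'$, the pair either has normal crossings or is a quotient of $(\IC^2,\text{line})$ by a cyclic group acting freely off the origin. So $\cT'=T_{S'}(-\log\Delta')$ is an orbifold vector bundle near $\Delta'$. Its restriction to a component $\Gamma$ of $\Delta'$ is an extension of a line bundle of degree $-(K_{S'}+\Delta')\cdot\Gamma$ by the trivial line bundle.

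Let $D'=\sum_\Gamma\ord_\Gamma(\theta)\,\Gamma$. Then $\theta$ gives a map $\cO(D')\to\cT'^{\otimes p}$ that is nonzero on each $\Gamma$. Therefore
\[
(K_{S'}+\Delta')\cdot\Gamma\ge0\quad\Longrightarrow\quad D'\cdot\Gamma\le0 .
\]
This applies to every exceptional curve. So the exceptional divisor $D'-\varphi^*D$ is effective, by the negativity lemma. It also applies to the strict transform $C'$ of $C$, by adjunction, because $C'$ meets $\Delta'-C'$ both over $H$ and over $F$. Hence $D\cdot C=\varphi^*D\cdot C'\le D'\cdot C'\le0$, as claimed.

The claim reads
\[
(F\cdot C)\,\nu(\theta)\le(H\cdot C)\deg\theta+(-C^2)\ord_f\theta .
\]
So we can take $\mu=\big((H\cdot C)\lambda+(-C^2)\mu_f\big)/(F\cdot C)$.

\medskip\noindent
\emph{Case II. There is no such curve.} An extremal ray of negative square is spanned by a curve, and a class of positive square is not extremal. So $R$ is spanned by a real class $P=H-\alpha F$ with $\alpha>0$ and $P^2=0$, and $P$ is nef. For a tensor $\theta$, let $D_\theta=\nu(\theta)F-(\deg\theta)H$. Then $D_\theta\cdot P$ has the sign of $\nu(\theta)-\alpha\deg\theta$. We will show that $D_\theta\cdot P\le0$, so that $\mu=\alpha\lambda$ works.

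Let $\cT=T_S(-\log(H+F))$. The tensor $\theta$ embeds $\cO(D_\theta)$ in the reflexive hull of $\cT^{\otimes p}$. On a normal $\IQ$-factorial complex projective variety, the maximal slope with respect to a movable real curve class is additive under reflexive tensor products \cite[Theorem 4.2]{GKP}. It is therefore enough to show that saturated subsheaves of $\cT$ have $P$-degree $\le0$.

Suppose that $\cT$ itself has positive degree, i.e., $(K_S+H+F)\cdot P<0$. Then $R$ is $K_S$-negative. Since $P^2=0$, its contraction is a fibration in rational curves. A general fibre $\Phi$ has $K_S\cdot\Phi=-2$ and meets both $H$ and $F$. So $(K_S+H+F)\cdot\Phi\ge0$, a contradiction.

A saturated subsheaf of rank one is $\cO(D_\xi)$ for a polynomial vector field $\xi$. Suppose that $\delta:=\nu(\xi)-\alpha\deg\xi>0$. For a polynomial $f\neq0$, let $\epsilon(f)=\alpha\deg f-\nu(f)$. Then $\epsilon(f)\ge0$ because $P$ is nef, and $\epsilon(\xi f)\le\epsilon(f)-\delta$ if $\xi f\neq0$. Thus $\xi^kf=0$ for $k>\epsilon(f)/\delta$. So a general orbit $O$ of $\xi$ is an affine line not passing through $b$, and $f|_O$ has degree at most $\epsilon(f)/\delta$.

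For rational $\beta$ with $0<\beta<\alpha$, the class $H-\beta F$ is ample. For $N$ large and divisible, a general member of $|N(H-\beta F)|$ is given by a polynomial $f$ with $\epsilon(f)=N(\alpha-\beta)$, having $N(H\cdot\overline O)$ zeros on $O$. Therefore $H\cdot\overline O\le(\alpha-\beta)/\delta$. Letting $\beta\to\alpha$ gives a contradiction.
\end{proof}

\section{Invariant of a tensor field}\label{sec:inv}

From now on, $X$ is an orbifold of dimension three, $E$ is a simple normal crossings divisor, and $\theta$ is a generator of a tensor field of degree $p$. Local statements refer to \'etale charts. As in \cite{BBGM}, a closed point is an \emph{$r$-point} if it lies on exactly $r$ components of $E$. We use coordinates $(u,x,y)$ with $E=(u=0)$ at a $1$-point, and $(u_1,u_2,x)$ with $E=(u_1u_2=0)$ at a $2$-point.

\subsection{The trace on a stratum}
Let $a\in E$. Insert forms $du_i/u_i$ in some of the slots of $\theta$, restrict the remaining slots to forms in the other coordinates, and set all $u_i=0$. Doing this in all possible ways gives a finite family $\Theta$ of tensors of degrees $\le p$ on the stratum through $a$. We call $\Theta$ the \emph{trace} of $\theta$. Its exponents are the exponents of $\theta$ whose $u$-components are zero.

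A change of generator or coordinates multiplies the members of $\Theta$ by a unit and adds to them contractions of other members with regular $1$-forms. So $\lambda(\Theta)$ is independent of these choices, for every valuation $\lambda$ that is nonnegative on the complete local ring of the stratum. In this section, we assume that \emph{the trace is nonzero near every point of $E$}.

Let $a$ be a $1$-point. Let $W(a)$ be the set of triples $(\rho,w_1,w_2)$, with $w_1\ge w_2\ge0$, such that $\lambda(\Theta)\ge\rho$ for some monomial valuation $\lambda$ with weights $(w_1,w_2)$ in formal coordinates of $E$ at $a$.

\begin{definition}\label{def:inv}
A $1$-point $a$ is \emph{unstable} if $W(a)$ contains a triple with $\rho>0$, and \emph{elementary} otherwise. Its invariant $\inv(a)$ is the lexicographic minimum of $(-\rho,w_1,w_2)$ over the triples of $W(a)$ such that
\[
\rho=1\ \text{ if $a$ is unstable},\qquad w_2\ge1\ \text{ if $a$ is elementary}.
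\]
A monomial valuation that realizes the minimum is \emph{optimal}.

At a $2$-point $a$, let $h(a)$ be the least exponent of the trace. If $h(a)>0$, then $a$ is \emph{unstable} and $\inv(a):=(-1,1/h(a),0)$. The other $2$-points, and all $3$-points, are \emph{elementary}.
\end{definition}

A larger invariant means a better singularity. By our assumption, $\theta$ does not vanish at a $3$-point.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item The minimum in Definition \ref{def:inv} exists and is rational.
\item For fixed $p$, there is no infinite strictly increasing sequence of values of $\inv$.
\item $\inv$ takes finitely many values on the unstable points of $X$, and only finitely many unstable points have $w_2>0$.
\item Blow up the closure of a stratum of $E$. Then the pull-back of $\theta$ is a generator, and its traces are nonzero. Points over an elementary point are elementary. Points over an unstable point $a$ have invariant $\inv(a)$.
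\end{enumerate}
\end{lemma}

\begin{proof}
(1) We first check that $W(a)$ is closed. Let $(\rho,w)$ be in its closure. Any finite set of exponents $\gamma$ with $\langle w,\gamma\rangle<\rho$ can be removed from $\Theta$ by a coordinate change. Removing all of them is a countable system of polynomial equations in countably many unknowns, namely the Taylor coefficients of the coordinate change and the inverse of its Jacobian at $a$. Since $\IC$ is uncountable and every finite subsystem is solvable, the system is solvable.

This proves existence in the unstable case. In the elementary case $\rho\le0$, so we can scale down to $w_2=1$. In fixed coordinates, $\lambda(\Theta)$ is then a concave function of $w_1\ge1$, with integer slopes. It is $\le0$, and it is $\ge-p$ at $w_1=1$. So it reaches its maximum at some $w_1\le p+1$, and existence follows by compactness. In optimal coordinates, the minimum is a vertex of a rational polyhedron determined by the Newton polygon of $\Theta$.

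(2) In every infinite sequence of monomial ideals in a fixed polynomial ring, some ideal contains a later one \cite{Mac}. Apply this to the exponents of the traces in optimal coordinates, translated by $(p,p)$, along a subsequence of points of one type. The later point then has an invariant that is no larger. For $2$-points the assertion is clear.

(3) Outside a finite set, at each $1$-point there are a coordinate $x$ and an integer $m$ such that the members of $x^{-m}\Theta$ are logarithmic along $x=0$ and, as such, do not all vanish at the point. By Lemma \ref{lem:order}(2), $\lambda(\Theta)\le m\lambda(x)$ for all $\lambda$. So the point is elementary if $m\le0$, and has invariant $(-1,1/m,0)$ if $m>0$. Only finitely many $m$ occur, and there are only finitely many unstable $2$-points.

(4) The logarithmic tangent sheaf pulls back isomorphically. So $\theta$ has no zero over a $3$-point. Over a $2$-point $a$, the $2$-points have the same value of $h$, and the $1$-points are of the kind described in (3), with $m=h(a)$.
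\end{proof}

\begin{lemma}\label{lem:unique}
At an unstable $1$-point with $w_2>0$, the optimal valuation is unique.
\end{lemma}

\begin{proof}
A monomial valuation with weights $w_1\ge w_2$ depends only on the curve defined by its first coordinate. Suppose that curves $x=0$ and $x'=0$ give distinct optimal valuations. Then their intersection number $k$ is less than $w_1/w_2$. We can choose a common second coordinate $y$ and write $x'=x-cy^k+\cdots$, with $c\neq0$.

Let $\Theta_0$ be the initial part of $\Theta$ for the weights $(kw_2,w_2)$, and let $\phi$ be its degree. By minimality of $w_1$, we have $\phi\le kw_2/w_1$. Let $m,m'$ be the orders of $\Theta_0$ along $x$ and $x-cy^k$. Then $1\le\phi+(w_1-kw_2)m$, so that $m\ge1/w_1$. Likewise $m'\ge1/w_1$. Lemma \ref{lem:degree} now gives $\phi\ge2kw_2/w_1$, a contradiction.
\end{proof}

\subsection{Behaviour in a weighted chart}\label{subsec:chart}
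Let $a$ be a $1$-point, unstable or elementary, with $\inv(a)=(-\rho,w_1,w_2)$ and $w_2>0$. Regular coordinates $(u,x,y)$ are \emph{optimal} if the monomial valuation $\lambda$ with weights $w$ in $(x,y)$ is optimal. Such coordinates exist, because the weights are positive. Let
\[
s_\theta:=\min\frac{\alpha}{\rho-w_1i-w_2j}\in(0,\infty],
\]
where the minimum is over the exponents $(\alpha,i,j)$ of $\theta$ with $w_1i+w_2j<\rho$. The number $s_\theta$ depends on the optimal coordinates, but its finite values lie in a discrete subgroup of $\IQ$ that does not.

Fix a rational number $s$ with $0<s\le s_\theta$. Write $(1,sw_1,sw_2)=(l,k_1,k_2)/l$, with $l,k_1,k_2$ coprime positive integers. Consider the chart
\begin{equation}\label{eq:chart}
u=\tau^l,\qquad x=\tau^{k_1}x',\qquad y=\tau^{k_2}y',
\end{equation}
on which the group $\boldsymbol\mu_l$ of $l$-th roots of unity acts. The tensor $\theta'=\tau^{-ls\rho}\theta$ is a generator. Its trace $\Theta'$ on $\tau=0$ comes from the exponents with $\alpha+s(w_1i+w_2j)=s\rho$. So $\Theta'$ is a family of polynomial tensors in $(x',y')$, of weighted degree $\le\rho$.

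The part of $\Theta'$ of degree $\rho$ has the same exponents as the $\lambda$-initial part $\Theta_0$ of $\Theta$. This remains true after a homogeneous change of the coordinates $(x,y)$. Hence every homogeneous valuation takes the same value on these two families.

By an \emph{Euler field of $\Theta'$}, we mean a polynomial vector field
\[
\eta=w_1x'\p_{x'}+w_2y'\p_{y'}+(\text{terms of negative degree})
\]
such that the Lie derivative along $\eta$ multiplies each member of $\Theta'$ by $\rho$. The Euler fields form an affine space, possibly empty.

\begin{lemma}\label{lem:chart}
\begin{enumerate}
\item For every point $b$ of $\tau=0$, we have $\inv(b)\ge\inv(a)$. If equality holds, then $\Theta'$ has an Euler field vanishing at $b$.
\item A $\boldsymbol\mu_l$-invariant Euler field $\eta$ determines optimal coordinates $(u,\tilde x,\tilde y)$ at $a$ for which $s_\theta>s$. The functions $\tilde x/\tau^{k_1}$ and $\tilde y/\tau^{k_2}$ vanish at the zero of $\eta$.
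\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $\inv(b)=(-\rho',w_1',w_2')\le\inv(a)$, and let $\nu$ be optimal at $b$. If $w_2'=0$, then $\Theta'$ vanishes on the formal curve defining $\nu$, so this curve is a branch of an algebraic curve. In all cases, therefore, Proposition \ref{prop:plane} provides a homogeneous valuation $\mu$. Let $m_1,m_2$ be its weights. Apply the proposition to the members of $\Theta'$, to $\p_{x'}$ and $\p_{y'}$, to $\p_{x'}\wedge\p_{y'}$, and to the coordinate functions centred at $b$. We get
\[
\mu(\Theta_0)\ge\rho',\quad \max m_i\le w_1',\quad m_1+m_2\le w_1'+w_2',\quad \min m_i\ge w_2'.
\]

If $a$ were elementary and $b$ unstable, then $(\lambda+\epsilon\mu)(\Theta)>\rho$ for small $\epsilon>0$, contradicting the optimality of $\lambda$. So $a$ and $b$ have the same type. For small $\epsilon>0$, the monomial valuation $\lambda_\epsilon=(1-\epsilon)\lambda+\epsilon\mu$ satisfies $\lambda_\epsilon(\Theta)\ge(1-\epsilon)\rho+\epsilon\rho'$, and it competes in the definition of $\inv(a)$. Optimality of $\lambda$ first forces $\rho'=\rho$, so that $w'\le w$. It then forces the larger weight of $\lambda_\epsilon$ to be $w_1$, and finally the smaller one to be $w_2$. It follows that $w'=w$ and $\mu=\lambda$.

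In particular, $\deg f\ge\nu(f)$ for every nonzero polynomial $f$. So, for each $t$, the space $V_t$ of polynomials of degree $\le t$ injects into $\widehat\cO_b/\{\nu>t\}$. Since $w'=w$, these two spaces have the same dimension. We can therefore choose coordinates for $\nu$ in $V_{w_1}$ and $V_{w_2}$, and their monomials of weight $\le t$ form a basis of $V_t$. In these polynomial coordinates, $\Theta'$ has weighted degree $\le\rho$ and weighted order $\ge\rho$. So it is homogeneous, and the weighted radial field of these coordinates is the required Euler field.

(2) The field $\eta$ acts on $V_t/V_{<t}$ as multiplication by $t$. So it has unique eigenfunctions $\tilde x'$ and $\tilde y'$, with eigenvalues $w_1$ and $w_2$, that differ from $x'$ and $y'$ by terms of lower degree. They vanish at the zero of $\eta$. By uniqueness, they transform under $\boldsymbol\mu_l$ as $x'$ and $y'$ do. Hence $\tilde x=\tau^{k_1}\tilde x'$ and $\tilde y=\tau^{k_2}\tilde y'$ are polynomials in $(u,x,y)$, congruent to $x$ and $y$ modulo $u$.

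The chart \eqref{eq:chart} for $(u,\tilde x,\tilde y)$ has coordinates $(\tau,\tilde x',\tilde y')$, and in these coordinates $\Theta'$ is homogeneous of degree $\rho$. So every exponent of $\theta$ with $w_1i+w_2j<\rho$ now satisfies $\alpha+s(w_1i+w_2j)>s\rho$. This says that $s_\theta>s$.
\end{proof}

\section{Three-dimensional resolution: outline of the proof}\label{sec:outline}

We say that $\theta$ is \emph{prepared} on $(X,E)$ if its generators vanish only at points of $E$ and its trace is nonzero near every point of $E$. In this case, the coefficient ideal $\cI$ locally contains a power of the equation of $E$.

\medskip\noindent
{\bf Step 1.} Preparation.

\begin{lemma}\label{lem:prepare}
There is a resolution of singularities $X\to X_0$, with a simple normal crossings divisor $E$ containing the inverse image of a given proper closed subset, on which $\theta$ is prepared.
\end{lemma}

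\begin{proof}
By Hironaka's theorem, we can find $(X,E)$ such that $E$ contains the given set and all zeros of the generators. Let $\mathcal M$ be the smallest ideal that contains $\cI$ and is stable under logarithmic derivations. It is locally generated by monomials in the $u_i$ \cite{ATW1}. Principalize $\mathcal M$ by blowing up closures of strata. These blowings-up preserve the logarithmic tangent sheaf, so the formation of $\cI$ and $\mathcal M$ commutes with them. After dividing $\theta$ by the resulting monomial, $\mathcal M$ is the unit ideal. Then $\cI$ is not contained in the ideal of any stratum.
\end{proof}

\noindent
{\bf Step 2.} Elimination of the unstable points.

\medskip
In the next two lemmas, $\theta$ is prepared and $v=(-1,w_1,w_2)$ is the least value of $\inv$ on the unstable points.

\begin{lemma}\label{lem:points}
Suppose that $w_2>0$, and let $\inv(a)=v$. Then there is a weighted blowing-up with centre $a$ after which $\theta$ is prepared and every unstable point over $a$ has invariant $>v$.
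\end{lemma}

\begin{lemma}\label{lem:curves}
Suppose that $w_2=0$. Then there is a finite sequence of weighted blowings-up of smooth curves in the boundary after which $\theta$ is prepared and every unstable point has invariant $>v$.
\end{lemma}

\noindent
{\bf Step 3.} A criterion for log canonicity.

\begin{theorem}\label{thm:lc}
A prepared tensor field on a three-dimensional orbifold is log canonical if and only if every point of $E$ is elementary.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Begin with Lemma \ref{lem:prepare}. As long as there are unstable points, the least value $v$ exists, by Lemma \ref{lem:basic}(3). We increase it by applying either Lemma \ref{lem:curves}, or Lemma \ref{lem:points} at each of the finitely many points with invariant $v$. By Lemma \ref{lem:basic}(2), this can be done only finitely often. At the end every point is elementary, and Theorem \ref{thm:lc} applies.
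\end{proof}

\section{Improving the invariant}\label{sec:improve}

\subsection{Proof of Lemma \ref{lem:points}}
Let $G$ be the stabilizer of $a$. By Lemma \ref{lem:unique}, $G$ preserves the optimal valuation $\lambda$. So we can choose a semi-invariant generator $\theta$, and optimal coordinates $(u,x,y)$ that are \emph{equivariant}: $u$ is semi-invariant, and $G$ acts linearly on $(x,y)$, respecting the weights.

If $s\le s_\theta$, then the valuation with weights $(1,sw_1,sw_2)$ takes the value $s$ on $\theta$. Since $u^N\in\cI$ for some $N$, Lemma \ref{lem:order}(2) gives $s_\theta\le N$. We can therefore choose equivariant optimal coordinates for which $s_\theta$ is maximal. Set $s=s_\theta$. The weights $(l,k_1,k_2)$ of \S\ref{subsec:chart} define a $G$-invariant weighted centre supported at $a$, hence a centre on $X$. Blow it up.

The $1$-points over $a$ lie in the chart \eqref{eq:chart}. Suppose that one of them has invariant $\le v$. Then $\Theta'$ has an Euler field, by Lemma \ref{lem:chart}(1). The finite group
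\[
\{(g,\zeta)\in G\times\IC^*:\ g^*u=\zeta^lu\}
\]
contains $\boldsymbol\mu_l$, acts linearly on the chart, and preserves the affine space of Euler fields. Averaging gives an invariant Euler field. The coordinates that it determines in Lemma \ref{lem:chart}(2) are equivariant, by uniqueness of the eigenfunctions. This contradicts the maximality of $s$.

The remaining points over $a$ are $2$-points. Each corresponds to an irreducible homogeneous curve $g(x,y)=0$. Its trace comes from the $\lambda$-initial part $\Theta_0$ of $\Theta$, and has least exponent $m=\ord_g\Theta_0$. We have to show that $m<1/w_1$. If $g$ is singular, this follows from Lemma \ref{lem:degree}, because $\deg\Theta_0=1$. Otherwise $g$ is a homogeneous coordinate. If $m\ge1/w_1$, then for small $\epsilon>0$ the valuation $(1-\epsilon)\lambda+\epsilon m^{-1}\ord_g$ takes a value $\ge1$ on $\Theta$, and its ordered weights are lexicographically smaller than $w$. This contradicts optimality.

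The traces on the new strata are nonzero, so $\theta$ is still prepared. \qed

\subsection{Proof of Lemma \ref{lem:curves}}\label{subsec:curves}
Here $v=(-1,1/h,0)$ for a positive integer $h$. An \emph{$h$-curve} is an irreducible closed curve in $E$, consisting generically of $1$-points, along which the trace has order $h$. There are finitely many $h$-curves. Every $1$-point with invariant $v$ lies on one, since the trace vanishes on the formal curve defining its optimal valuation.

We will use the following form of the Tschirnhausen transformation. Let $\vartheta=\sum_{j\le h}x^j\vartheta_j$ be a tensor, where the $\vartheta_j$ are invariant under scaling of $x$ and $\vartheta_h\neq0$. Consider tuples of $1$-forms whose entries are $dx$ or forms in the other variables. Among those on which $\vartheta_h$ is nonzero, fix one with the least number $e$ of entries $dx$. Let $\Psi(\vartheta)$ be the value of $\vartheta$ on this tuple. If $r$ is a function of the other variables, then
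\begin{equation}\label{eq:tsch}
\vartheta\text{ is homogeneous of degree $h$ in }x-r\quad\Longrightarrow\quad\Psi(\vartheta)=\kappa\,(x-r)^{h+e},
\end{equation}
with $\kappa\neq0$ independent of $x$. Indeed, write $dx=d(x-r)+dr$. The terms involving $dr$ vanish, by minimality of $e$.

\medskip\noindent
\emph{Step 1. The $h$-curves are smooth and have normal crossings with $E$.}
Let $f$ be a local equation of an $h$-curve in a component $E_1$ of $E$, and apply \eqref{eq:factor} on $E_1$. If $f$ were singular at a $1$-point, then the valuation with weights $(1,1)$ would take a value $\ge2h$ on the trace, contradicting the minimality of $v$.

At a $2$-point $a$, where $E_1=(u_1=0)$, apply \eqref{eq:factor} to the curve $fu_2=0$, which is singular at $a$. Vector fields tangent to this curve have the form $Au_2\p_{u_2}+B\p_x$ with $B(a)=0$. Hence $h\ge h(a)\ge h\cdot\ord_xf(0,x)$. So the $h$-curve is smooth and transverse to $u_2=0$. It contains no $3$-point, since $\theta$ vanishes along it.

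\medskip\noindent
\emph{Step 2. Blowing up an $h$-curve does not make the invariant worse.}
Let $C=(u=x=0)$ be an $h$-curve, and let $y$ be a third coordinate. For $c\le1$, the monomial valuation with weights $(1,c,0)$ depends only on $C$ and $E$. Let $c=k/l$, in lowest terms, be the largest $c\le1$ for which this valuation takes the value $ch$ on $\theta$. Thus $c$ is the minimum of $1$ and the ratios $\alpha/(h-j)$, over the exponents $(\alpha,j,\gamma)$ with $j<h$. Blow up $C$ with weights $(l,k)$ for $(u,x)$. The new generator is obtained by dividing $\theta$ by the $kh$-th power of the equation of the exceptional divisor.

Let $a\in C$ be a $1$-point. The trace at $a$ has an exponent $(h,\gamma)$ with $\gamma\le0$. Otherwise the weights $((1-\epsilon)/h,\epsilon)$ would give an invariant smaller than $v$. This exponent shows that the $2$-point over $a$ is elementary.

The other points over $a$ lie in the chart $u=\tau^l$, $x=\tau^kx'$. There the trace $\Theta'$ has $x'$-exponents $\le h$, and it has the exponent $(h,\gamma)$. Both properties persist under substitutions $x'\mapsto x'-g(y)$. We can thus assume that a given point $b$ over $a$ is the origin. We claim that
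\[
\nu(\Theta')\le hw_1'
\]
for every monomial valuation $\nu$ at $b$ with weights $w_1'\ge w_2'$. It follows that $\inv(b)\ge v$.

If the first coordinate of $\nu$ is $x'-g(y)$, or if $\nu$ is monomial in $(x',y)$, then the exponent $(h,\gamma)$ proves the claim. Otherwise the first coordinate is $y-rx'^d+\cdots$, with $r\neq0$, $d\ge2$ and $dw_2'<w_1'$. Let $\Theta_0'$ be the initial part of $\Theta'$ for the weights $(1,d)$ on $(x',y)$, and let $\phi$ be its degree. Then $\phi\le h+d\gamma\le h$. Let $m_0,m$ be the orders of $\Theta_0'$ along $y$ and $y-rx'^d$. Since $(\phi-dm_0,m_0)$ is an exponent, $\phi-dm_0\le h$. By Lemma \ref{lem:degree}, $dm\le\phi-dm_0\le h$. Therefore
\[
\nu(\Theta')\le w_2'\phi+(w_1'-dw_2')\,m\le hw_1'/d,
\]
which proves the claim.

If $a\in C$ is a $2$-point, take $y=u_2$. Then $(0,h,0)$ is an exponent of $\theta$. So the generator does not vanish at the $3$-point over $a$. On the curve of $2$-points over $a$, the trace has highest exponent $h$, so $h(b)\le h$ at each of its points $b$.

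Thus $\theta$ remains prepared, and $\inv\ge v$ at all unstable points. In particular, Step 1 still applies.

\medskip\noindent
\emph{Step 3. Finitely many such blowings-up remove all $h$-curves.}
The fibres over $C$ are not $h$-curves, because $\gamma\le0$. So a new $h$-curve is given by $x'=r$, with $r$ algebraic over the function field of $C$, and $\Theta'$ is homogeneous of degree $h$ in $x'-r$. By \eqref{eq:tsch}, $r$ is unique, and hence rational.

If $c<1$, then $l>1$, and invariance under $\boldsymbol\mu_l$ gives $r=0$. This is impossible, since $\Theta'$ has an exponent with $j<h$ by the definition of $c$. If $c=1$, there is at most one new $h$-curve, and it is a section over $C$. Suppose that this occurs $i$ times in succession. Then at the generic point of $C$ there are parameters $(u,x_i)$ such that the valuation with weights $(1,i)$ takes the value $ih$ on $\theta$. Since $u^N\in\cI$ for some $N$, Lemma \ref{lem:order}(2) bounds $i$.

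\medskip\noindent
\emph{Step 4. The $2$-points.}
It remains to ensure that no $2$-point $a$ with $h(a)=h$ survives Step 3. For this, we make some preliminary blowings-up of strata.

Let $a$ be such a point. Define $e$ and $\Psi$ from the term of $\theta$ with exponent $(0,0,h)$ in $(u_1,u_2,x)$, using the forms $du_1/u_1$, $du_2/u_2$ and $dx$. There is a formal change $x\mapsto x-g(u_1,u_2)$, with $g(0)=0$, after which the coefficient of $x^{h+e-1}$ in $\Psi(\theta)$ is zero. Indeed, that coefficient is the sum of its original value, of $\kappa(h+e)g$, and of terms in $g$ and the $u_i\p_{u_i}g$ that are nonlinear or have coefficients in $(u_1,u_2)$; this uses the minimality of $e$. So we can solve for $g$ by successive approximation.

For $\beta\in\IQ_{\ge0}^2$, let $\theta^\beta$ be the sum of the terms of $\theta$ with exponents $((h-j)\beta,j)$, $j\le h$. By \eqref{eq:tsch},
\begin{equation}\label{eq:star}
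\text{no $\theta^\beta$ is homogeneous in $x-ru^\beta$, for $r\in\IC^*$.}
\end{equation}
This property is preserved by the monomial substitutions below.

Let $\Pi$ be the convex hull of the quadrants $\alpha/(h-j)+\IR^2_{\ge0}$, over the exponents $(\alpha,j)$ of $\theta$ with $j<h$. It is nonempty, since $\theta$ does not vanish on $x=0$. It has finitely many vertices, all rational, and $0\notin\Pi$. After finitely many blowings-up of curves of $2$-points, $\Pi$ has a single vertex $(c_1,c_2)\neq0$ at every $2$-point over $a$. By Lemma \ref{lem:basic}(4), these blowings-up do not change $v$. We do this for all such $a$, and only then carry out Step 3.

We claim that, throughout Step 3, every $2$-point with invariant $v$ has coordinates in which \eqref{eq:star} holds and $\Pi$ has a single vertex $(c_1,c_2)\neq0$.

Suppose that the $h$-curve being blown up passes through such a point and lies in $u_1=0$. By Step 1, it is given there by $x=g(u_2)$. If $g=ru_2^d+\cdots$ with $r\neq0$, then $\theta^{(0,d)}$ is homogeneous in $x-ru_2^d$, contrary to \eqref{eq:star}. So $g=0$, $c_1>0$ and $k/l=\min(1,c_1)$. In the chart $u_1=\tau^l$, $x=\tau^kx'$, the vertex becomes $(lc_1-k,c_2)$.

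If the new vertex is nonzero, then the trace on $\tau=u_2=0$ has the single exponent $h$. So only the point $x'=0$ of this curve is unstable, and the claim holds there. If the new vertex is zero, then the trace comes from $\theta^{(c_1,c_2)}$. It is not homogeneous in $x'$, and by \eqref{eq:star} it is not homogeneous in any $x'-r$. So $h(b)<h$ at every point $b$ of the curve. This proves the claim.

At a point as in the claim, some $c_i$ is positive, and then $u_i=x=0$ is a branch of an $h$-curve. So when no $h$-curve is left, no point has invariant $v$. \qed

\section{Elementary points are log canonical}\label{sec:lc}

In this section we prove Theorem \ref{thm:lc}. For plane curves, the corresponding fact is that the log canonical threshold is computed by a weighted blowing-up \cite{Var,Kaw}.

Suppose that $a$ is unstable. Take a monomial valuation with rational weights that is positive on the trace, and give the $u_i$ large weights. The resulting divisorial valuation is positive on $\theta$. So $\theta$ is not log canonical.

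Conversely, assume that all points of $E$ are elementary, and let $\nu$ be a divisorial valuation centred on an \'etale chart. We have to show that $\nu(\theta)\le0$. If the centre of $\nu$ is not contained in $E$, this follows from Lemma \ref{lem:order}(2).

Otherwise, blow up strata containing the centre until it lies on a single component $u=0$ of $E$. This stops because the log discrepancy of $\nu$ over the smooth variety, taken without boundary, decreases each time. By Lemma \ref{lem:basic}(4), the hypothesis and the value $\nu(\theta)$ are unchanged.

Normalize $\nu$ to have value group $\IZ$, adjoin a root of $u$ of order $\nu(u)$, and extend $\nu$. The extension is unramified at $\nu$, and the trace changes only by constant factors. So we can assume that
\begin{equation}\label{eq:norm}
\nu(u)=1\quad\text{and}\quad\nu\text{ takes integer values.}
\end{equation}
For any function $x$ that is part of a regular system of parameters at the centre, $\nu(x)$ is bounded by the log discrepancy of $\nu$.

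\medskip\noindent
\emph{Case I. The centre has positive dimension.}
If it is the divisor $u=0$, then $\nu(\theta)=0$. Suppose that it is a curve $C$. Since a general point of $C$ is elementary, the order $m$ of the trace along $C$ is $\le0$. Pass to the strict henselization at the generic point of $C$, and choose parameters $(u,x)$ with $\nu(x)$ maximal. The residue of $x/u^{\nu(x)}$ is then not in the residue field of this ring, which is algebraically closed. So that residue is transcendental, and $\nu$ is monomial in $(u,x)$. Hence $\nu(\theta)\le m\,\nu(x)\le0$.

\medskip\noindent
\emph{Case II. The centre is a point $a$.}
Let $\inv(a)=(-\rho,w_1,w_2)$, so that $\rho\le0$ and $w_2>0$. For optimal coordinates $(u,x,y)$, set
\[
s=\min\{s_\theta,\ \nu(x)/w_1,\ \nu(y)/w_2\}.
\]
These numbers are bounded and lie in a discrete subgroup of $\IQ$. Choose optimal coordinates for which $s$ is maximal, and pass to the chart \eqref{eq:chart}. An extension of $\nu$ has its centre on $\tau=0$ in this chart, and
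\[
\nu(\theta)=s\rho+\nu(\theta')\le\nu(\theta').
\]
By Lemma \ref{lem:chart}(1), every point of $\tau=0$ is elementary. If the new centre has positive dimension, we conclude by Case I, after restoring \eqref{eq:norm}.

Suppose that the new centre is a point $b$. Then $b$ is fixed by $\boldsymbol\mu_l$. Indeed, if $x'(b)\neq0$, then $k_1/l=\nu(x)$ is an integer by \eqref{eq:norm}, so $x'$ is invariant; the same holds for $y'$.

If $\inv(b)=\inv(a)$, then $\Theta'$ has an Euler field vanishing at $b$. Its average over $\boldsymbol\mu_l$ also vanishes at $b$. Lemma \ref{lem:chart}(2) then gives optimal coordinates with $s_\theta>s$, $\nu(\tilde x)>sw_1$ and $\nu(\tilde y)>sw_2$. This contradicts the maximality of $s$. So $\inv(b)>\inv(a)$.

We now restore \eqref{eq:norm} and repeat the argument at $b$. By Lemma \ref{lem:basic}(2), we reach Case I after finitely many repetitions. This proves Theorem \ref{thm:lc}, and completes the proof of Theorem \ref{thm:main}. \qed

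\end{document}
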